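\documentclass[reqno]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cu}{curl}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Generic low Mach number limit in a periodic domain]
{Generic low Mach number limit for the full compressible magnetohydrodynamic equations in a periodic domain}
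\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the viscous, resistive, heat-conducting compressible magnetohydrodynamic equations on $\T^3$, with large temperature variations and large ill-prepared initial data. For a dense $G_\delta$ set of pairs of initial data and heat sources, the solutions are shown to converge as the Mach number tends to zero, on the whole lifespan of the limit. The limit differs from the one found in the whole space. It is the unique solution of a closed system in which infinitely many acoustic modes exert a force on the flow, while their energies obey explicit growth and damping laws. For any prescribed heat source, in particular for none, we prove convergence locally in time for an explicit dense set of data. The results also hold for the Navier--Stokes--Fourier equations.
\end{abstract}

\maketitle

\section{Introduction}

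This paper concerns the low Mach number limit of the full compressible magnetohydrodynamic (MHD) equations on the torus $\T^3=\R^3/\mathbb Z^3$. In dimensionless form, with Mach number $\epsilon$ and $D_t=\partial_t+u\cdot\nabla$, they read
\begin{align*}
&\partial_t\rho+\dv(\rho u)=0,\\
&\rho D_tu+\epsilon^{-2}\nabla P=\dv\Psi(u)+\cu H\times H,\\
&\partial_tH-\cu(u\times H)=\nu\Delta H,\qquad \dv H=0,\\
&\rho D_t\theta+(\gamma-1)P\dv u=\gamma(k\Delta\theta+Q)+\epsilon^2(\gamma-1)\cD .
\end{align*}
The unknowns are the density $\rho$, the velocity $u$, the magnetic field $H$ and the temperature $\theta$. The pressure is $P=\rho\theta$, and
\[
\Psi(u)=\mu(\nabla u+\nabla u^\top)+\mu'\dv u\,\mathbf I_3,\qquad
\cD=\Psi(u):\nabla u+\nu|\cu H|^2 .
\]
The constants satisfy $\gamma>1$, $\mu,\nu,k>0$ and $\mu_*:=2\mu+\mu'>0$. The function $Q(t,x)$ is a given heat source, as in \cite{A06b}. We take it of mean zero in $x$, so that the background pressure stays constant.

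Following \cite{A06}, we put $P=e^{\epsilon p}$. With $a=e^{-\epsilon p}$ and $S=k\Delta\theta+Q$, the equations for $U=(p,u,H,\theta)$ become
\begin{align}
&D_tp+\frac\gamma\epsilon(\dv u-aS)=\epsilon(\gamma-1)a\cD,\label{e1}\\
&D_tu+\frac1\epsilon\theta\nabla p=a\theta\,[\dv\Psi(u)+\cu H\times H],\label{e2}\\
&\partial_tH-\cu(u\times H)=\nu\Delta H,\qquad\dv H=0,\label{e3}\\
&D_t\theta+(\gamma-1)\theta\dv u=a\theta\,[\gamma S+\epsilon^2(\gamma-1)\cD].\label{e4}
\end{align}
For $\gamma=2$ and $Q=0$ this is the system of Jiang, Ju, Li and Xin \cite{JJLX}, who use $\log\theta$ as unknown. They justified the limit in $\R^3$, where sound escapes to infinity. They also pointed out that in multi-dimensional periodic domains the problem with general data is open, even without a magnetic field.

On the torus the sound stays. It is governed by the operator $A_\theta=-\dv(\theta\nabla\,\cdot\,)$, which depends on the solution. Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be its eigenvalues, let $\phi_j$ be real orthonormal eigenfunctions, and let $\omega_j=\sqrt{\gamma\lambda_j}$. To a state $U$ we attach the functions of mean zero
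\[
d=\dv u-S,\qquad \psi=-A_\theta^{-1}d ,
\]
the slow velocity, and the energies of the acoustic modes:
\begin{equation}\label{split}
w[U]=u-\theta\nabla\psi,\qquad
e_j[U]=\frac1{2\gamma}\la p,\phi_j\ra^2+\frac{\lambda_j}2\la\psi,\phi_j\ra^2\quad(j\ge1).
\end{equation}
Suppose that the eigenvalues remain simple, and that the resonances $\omega_i+\omega_j=\omega_l$ ($i,j,l\ge1$) take no time. Averaging over the acoustic phases then suggests that $(w[U],H,\theta,e_j[U])$ tends to a solution $(w,B,\vartheta,e_j)$ of
\begin{align}
&\dv w=k\Delta\vartheta+Q,\qquad \partial_t\vartheta+w\cdot\nabla\vartheta=\vartheta\dv w,\label{l1}\\
&\vartheta^{-1}(\partial_tw+w\cdot\nabla w)+\nabla\pi=\dv\Psi(w)+\cu B\times B+\mathbf F,\label{l2}\\
&\partial_tB-\cu(w\times B)=\nu\Delta B,\qquad\dv B=0,\label{l3}\\
&\frac{de_j}{dt}=G_je_j\qquad(j\ge1).\label{l4}
\end{align}
Here $\lambda_j,\phi_j$ belong to $A_{\vartheta(t)}$ and, with $b_j=\vartheta\nabla\phi_j$,
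\begin{align}
\mathbf F={}&\sum_{j\ge1}\frac{e_j}{2\lambda_j}|\nabla\phi_j|^2\,\nabla\vartheta,\label{force}\\
G_j={}&\Big(\frac12-\gamma\Big)\int\phi_j^2\dv w
-\frac1{\lambda_j}\int\vartheta\,\nabla\phi_j\otimes\nabla\phi_j:\nabla w\nonumber\\
&-\frac1{\lambda_j}\int\Psi(b_j):\nabla b_j
+\frac k{\lambda_j}\int\vartheta\Delta\phi_j\,(\vartheta\Delta\phi_j+\gamma\lambda_j\phi_j).\label{rate}
\end{align}
If all $e_j$ vanish, this is the limit system of \cite{JJLX}. For $\vartheta=1$ and $w=0$ one finds the Stokes--Kirchhoff rate $G_j=-(\mu_*+(\gamma-1)k)\lambda_j$.

Our aim is to justify \eqref{l1}--\eqref{l4}. Write $\|\cdot\|_\ell$ for the norm of $H^\ell(\T^3)$, and $\dot H^\ell$ for the subspace of functions of mean zero. The spaces of data and of sources are
\begin{gather*}
X^s=\{(p,u,H,\theta)\in H^s\times H^s\times H^s\times H^{s+1}:\ \dv H=0,\ \theta>0\},\\
\cQ^s=C^1([0,\infty);\dot H^s),
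\end{gather*}
the latter with $C^1$ convergence on bounded intervals. A datum $U_0=(p_0,u_0,H_0,\theta_0)$ gives the initial condition
\begin{equation}\label{l5}
(w,B,\vartheta,e_j)|_{t=0}=(w[U_0],H_0,\theta_0,e_j[U_0]).
\end{equation}
Put
\[
\cK_\ell(t)=\|(w,B)\|_\ell+\|\vartheta\|_{\ell+1}+\|1/\vartheta\|_{L^\infty}+\sum_j\lambda_j^\ell e_j .
\]
By a \emph{solution} of \eqref{l1}--\eqref{l4} we mean one that is continuous in time with values in $L^2$, has $\cK_s$ locally bounded, and satisfies the following for each $j$: either $e_j\equiv0$, or $\lambda_j$ is simple at all times and \eqref{l4} holds.

We can now state the main result. It involves no smallness assumption.

\begin{thm}\label{main}
Let $s\ge6$ be an even integer. There is a dense $G_\delta$ subset $\mathcal G$ of $X^s\times\cQ^s$ such that every $(U_0,Q)\in\mathcal G$ has the following properties.

{\rm(i)} The problem \eqref{l1}--\eqref{l4}, \eqref{l5} has a unique maximal solution, defined on an interval $[0,T^*)$. If $T^*<\infty$, then $\cK_{s-1}$ is unbounded on $[0,T^*)$. All eigenvalues of $A_{\vartheta(t)}$ are simple for every $t$, and for almost every $t$ there is no resonance.

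{\rm(ii)} Let $U_0^\epsilon\to U_0$ in $X^s$ and let $T<T^*$. For small $\epsilon$, the solution $U^\epsilon$ of \eqref{e1}--\eqref{e4} with datum $U^\epsilon_0$ exists on $[0,T]$ and is bounded in $X^s$ uniformly in $\epsilon$. As $\epsilon\to0$,
\begin{equation}\label{conv}
\|(w[U^\epsilon]-w,H^\epsilon-B)\|_{s-1}+\|\theta^\epsilon-\vartheta\|_s
+\sum_j\lambda_j^{s-1}\big|e_j[U^\epsilon]-e_j\big|\longrightarrow0
\end{equation}
uniformly on $[0,T]$, and $(p^\epsilon,u^\epsilon)\rightharpoonup(\int p_0,w)$ weakly-$*$ in $L^\infty(0,T;H^s)$.

{\rm(iii)} One has $\cu\mathbf F\ne0$ near $t=0$. Thus the limit does not solve the system obtained in the whole space.
\end{thm}

For a prescribed source we have an explicit criterion.

\begin{thm}\label{second}
Let $s\ge6$ be even and let $Q\in\cQ^s$ be arbitrary, for instance $Q=0$. Suppose that $U_0\in X^s$ satisfies, for some $N$, the following conditions at $t=0$:
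\begin{gather*}
\lambda_1,\dots,\lambda_N\text{ are simple},\qquad e_j[U_0]=0\ \text{ for }j>N,\\
\omega_i+\omega_j\ne\omega_l\ \text{ for }1\le i,j\le N\text{ and all }l .
\end{gather*}
Then \eqref{l1}--\eqref{l4}, \eqref{l5} has a unique solution on some interval $[0,T]$ with $T>0$, and the conclusions of Theorem \ref{main}{\rm(ii)} hold on this interval. Such data are dense in $X^s$.
\end{thm}

Let us explain the difficulty and the proof. The quantities $\mathbf F$ and $G_j$ are discontinuous where eigenvalues cross, and at a crossing the modes can exchange energy in a way that the data do not determine, as Takens \cite{Ta} found in finite dimensions. Crossings are expected to have codimension two, so that a typical path $\vartheta(t)$ should miss them. But this path is driven by the discontinuous force, so the usual transversality argument does not apply. Heat conduction adds two obstacles: the evolution is irreversible, and the actions $e_j/\omega_j$ are no longer conserved.

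The proof has three steps.
\begin{enumerate}
\item For all data, we describe the limit points by invariant measures of the acoustic flow, in the spirit of \cite{AV}. We prove a weak-strong uniqueness theorem for them with respect to solutions with finitely many excited modes.
\item We prove that crossings, and degenerate resonances, do have codimension at least two. First order perturbation theory, on which such results are usually based (see \cite{Te}), can degenerate for $A_\theta$. We use instead the second variation in highly oscillatory directions.
\item We construct a density path without crossings from a Galerkin system, to which Liouville's theorem applies. We then show that this path is the \emph{exact} density of a solution with a slightly different heat source.
\end{enumerate}
A category argument of the type introduced by Orlicz \cite{Or} finally passes from finitely many modes to generic data.

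\begin{rem}
By the Kuratowski--Ulam theorem, there is a residual set of sources, containing arbitrarily small ones, for each of which the conclusions of Theorem \ref{main} hold for a residual set of data. We do not prove that $Q=0$ is one of these sources. For $Q=0$ we obtain only Theorem \ref{second} and the description of all limit points in Lemma \ref{compact}. The source is varied only in Proposition \ref{dense}.
\end{rem}

\begin{rem}
All our constructions preserve the condition $H=0$. Both theorems therefore hold, with the same proofs, for the Navier--Stokes--Fourier equations.
\end{rem}

We next recall the related work. For isentropic flows, or for small temperature variations, the acoustic operator has constant coefficients and the periodic problem with general data is well understood \cite{S94,LM,Da,FN}. For large variations, M\'etivier and Schochet \cite{MS01} obtained uniform estimates for the Euler equations, and Alazard \cite{A06,A06b} for the full Navier--Stokes equations. Their estimates cover the torus, but their convergence theorems, like that of \cite{JJLX}, rest on dispersion in the whole space. In domains with boundary, Sun \cite{Sun} proved uniform estimates for general data, and convergence in exterior domains. Ju and Ou \cite{JO} and Gu, Jiang, Ju and Ou \cite{GJJO} treated bounded domains with well-prepared data.

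The closest work is that of M\'etivier and Schochet \cite{MS03} on the periodic Euler equations. They proved convergence in one dimension and a generic averaging theorem for certain Fourier truncations, and they derived the generic limit equations formally in several dimensions. The idea that the limit should be sought for generic data is theirs. Bresch, Desjardins, Grenier and Lin \cite{BDGL} derived formally the acoustic force for viscous flows, and ordinary differential equations modelling a crossing are studied in \cite{BDG}. In physics the force \eqref{force} is known as the cause of baroclinic acoustic streaming \cite{KAB,MC}. We know of no earlier justification of a closed limit system for a heat-conducting gas with large temperature variations and ill-prepared data in a multi-dimensional periodic domain.

The plan is the following. Section 2 fixes the notation and separates slow and fast variables. Section 3 proves the uniform estimates. Section 4 carries out the averaging and proves Theorem \ref{second}. Section 5 contains the genericity arguments and the proof of Theorem \ref{main}.

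\section{Preliminary}

From now on $s\ge6$ is even. We write $\la\cdot,\cdot\ra$ for the $L^2$ product, $\bar f$ for the mean of $f$, and $\PP$ for the orthogonal projection onto divergence-free fields. We set
\[
|U|_\ell=\|(p,u,H)\|_\ell+\|\theta\|_{\ell+1}+\|1/\theta\|_{L^\infty}.
\]
We use freely the Moser estimates for compositions and the inequalities
\begin{gather*}
\|fg\|_\ell\le C(\|f\|_{L^\infty}\|g\|_\ell+\|f\|_\ell\|g\|_{L^\infty}),\\
\|fg\|_\ell\le C\|f\|_r\|g\|_\ell,\qquad\|[\partial^\alpha,f]g\|_0\le C\|f\|_r\|g\|_{r-1},
\end{gather*}
where $r\ge3$ and $0\le\ell,|\alpha|\le r$. The next lemma collects standard facts from elliptic theory and perturbation theory \cite{Ka}.

\begin{lem}\label{spec}
{\rm(a)} Let $r\ge3$ and $0\le\ell\le r$. Then $A_\theta:\dot H^{\ell+1}\to\dot H^{\ell-1}$ is an isomorphism, with bounds depending only on $\|\theta\|_r+\|1/\theta\|_{L^\infty}$. With the same dependence, $\sum_j\lambda_j^\ell\la f,\phi_j\ra^2$ is equivalent to $\|f\|_\ell^2$ on $\dot H^\ell$ for $0\le \ell\le r+1$.

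{\rm(b)} The eigenvalues are continuous functions of $\theta\in C(\T^3)$, $\theta>0$, and $\lambda_j(\theta)/\lambda_j(1)$ lies between $\min\theta$ and $\max\theta$. If a finite group of eigenvalues is separated from the others, then the sum of its eigenspaces has, locally, an orthonormal basis depending smoothly on $\theta\in C(\T^3)$ with values in $H^1$, and on $\theta\in H^r$ with values in $H^{r+1}$.

{\rm(c)} If $\lambda_j$ is simple, the derivatives with respect to $\theta$ in the direction $h$ satisfy $\la\dot\phi_j[h],\phi_j\ra=0$ and
\begin{equation}\label{pert}
\dot\lambda_j[h]=\int h|\nabla\phi_j|^2,\qquad
(A_\theta-\lambda_j)\dot\phi_j[h]=\dv(h\nabla\phi_j)+\dot\lambda_j[h]\phi_j .
\end{equation}
\end{lem}

We split a state into the mean pressure $\bar p$, the slow variables $Z$ and the fast variables $z$:
\[
Z=(\theta,m,H),\quad m=\PP(u/\theta),\qquad z=(q,d),\quad q=p-\bar p .
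\]
Let $Y^\ell=H^{\ell+1}\times H^\ell\times H^\ell$ and $|Z|_\ell=\|Z\|_{Y^\ell}+\|1/\theta\|_{L^\infty}$. The velocity is recovered from
\begin{equation}\label{W}
u=W+\theta\nabla\psi,\qquad W=W(t,Z)=\theta\big(m+\nabla A_\theta^{-1}(\dv(\theta m)-S)\big).
\end{equation}
Indeed, $W=w[U]$ is the only field with $\PP(W/\theta)=m$ and $\dv W=S$. By Lemma \ref{spec}, $(U,Q)\mapsto(\bar p,Z,z,Q)$ is a homeomorphism. For $\ell=s-1$ and $\ell=s$, a bound on $|U|_\ell$ is equivalent to bounds on $\bar p$, $|Z|_\ell$ and $\sum\lambda_j^\ell e_j[U]$. Note also that
\begin{equation}\label{curl}
\cu u=\theta\cu m+\nabla\log\theta\times u,\qquad \dv\Psi(u)=\mu_*\nabla\dv u-\mu\cu\cu u .
\end{equation}

In these variables, \eqref{e1}--\eqref{e4} takes the form
\begin{equation}\label{sf}
\partial_tp+\frac\gamma\epsilon d=F_p,\qquad
\partial_td-\frac1\epsilon A_\theta p=\dv F_v,\qquad
\partial_tZ=(F_\theta,F_m,F_H),
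\end{equation}
where
\begin{align*}
F_p&=-u\cdot\nabla p+\gamma\epsilon^{-1}(a-1)S+\epsilon(\gamma-1)a\cD,\\
F_\theta&=-u\cdot\nabla\theta+\theta S-(\gamma-1)\theta d+\gamma(a-1)\theta S+\epsilon^2(\gamma-1)a\theta\cD,\\
F_v&=-u\cdot\nabla u+a\theta[\dv\Psi(u)+\cu H\times H]-k\nabla F_\theta-\nabla\Delta^{-1}\partial_tQ,\\
F_m&=\PP\{a[\dv\Psi(u)+\cu H\times H]-\theta^{-1}u\cdot\nabla u-\theta^{-2}F_\theta u\},\\
F_H&=\cu(u\times H)+\nu\Delta H .
\end{align*}

For fixed $\epsilon$, the theory of hyperbolic-parabolic systems \cite{VH}, together with parabolic regularity for \eqref{e4}, gives for each datum in $X^s$ a unique solution that is continuous with values in $X^s$. It can be continued as long as $|U|_s$ stays bounded. The estimates that we need uniformly in $\epsilon$ are the following.

\begin{prop}\label{unif}
Given $Q\in\cQ^s$ and $R,T>0$, there are $\epsilon_0,\delta,C>0$ such that the following holds for $\epsilon\le\epsilon_0$ and $0\le t_0\le T$.

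{\rm(a)} If $|U(t_0)|_s\le R$, then the solution exists on $[t_0,t_0+\delta]$, and $|U|_s\le C$ there.

{\rm(b)} If $|U(0)|_s\le R$ and $|U|_{s-1}\le R$ on $[0,t_0]$, then $|U|_s\le C$ and $|\bar p-\bar p(0)|\le C\epsilon$ on $[0,t_0]$.
\end{prop}

Part (a) is a periodic variant of the estimates of \cite{A06,JJLX}. We give a proof because part (b) is needed to reach the whole lifespan. The use of powers of the acoustic operator comes from \cite{MS01}, and that of the corrected divergence $d$ from \cite{A06}.

\section{Uniform estimates}

By the usual approximation of the data and the source, it is enough to consider smooth solutions. Write $A=A_\theta$ and
\begin{gather*}
\tau=k\Delta\theta,\qquad c=(\gamma-1)k,\qquad\beta=(\mu_*+k)/c,\\
\cN=1+|U|_s,\qquad\cS=\|(u,H)\|_{s+1}+\|\theta\|_{s+2}.
\end{gather*}
We use the energy
\[
\cE=1+\gamma^{-1}\|A^{\frac s2}p\|_0^2+\|A^{\frac{s-1}2}d\|_0^2+\beta\|A^{\frac{s-1}2}\tau\|_0^2
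+\|m\|_s^2+\|H\|_s^2+\bar p^2+\bar\theta^2 .
\]
By Lemma \ref{spec}(a) and \eqref{W}, $\cE$ is equivalent to $\cN^2$, with constants that depend only on $\|Q\|_s$ and $\Theta:=\|\theta\|_s+\|1/\theta\|_{L^\infty}$.

\begin{lem}\label{energy}
If $|U|_{s-1}+\|Q\|_s+\|\partial_tQ\|_s\le R$ and $\epsilon\le\epsilon_0(R)$, then $d\cE/dt\le C(R)\cE$.
\end{lem}

\begin{proof}
All constants depend on $R$. We have $\|a-1\|_{s-1}\le C\epsilon$ and $\|a-1\|_s\le C\epsilon\cN$. The product estimates give
\begin{gather}
\|\partial_t\theta\|_{s-2}\le C,\qquad\|\partial_t\theta\|_{s-1}\le C\cN,\qquad
\|F_p+u\cdot\nabla p\|_s\le C(\cN+\cS),\label{u1}\\
\|F_\theta-\theta(\tau-(\gamma-1)d)\|_s\le C(\cN+\epsilon\cS).\nonumber
\end{gather}
Observe that $\Delta(\theta f)=-Af+\dv(f\nabla\theta)$ and
\[
\dv(\theta\dv\Psi(u))=-\mu_*A(d+\tau+Q)-\mu\nabla\theta\cdot\cu\cu u .
\]
Together with \eqref{curl}, this yields
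\begin{align*}
&\partial_td-\epsilon^{-1}Ap+(\mu_*+c)Ad+(\mu_*-k)A\tau=r_d,\\
&\partial_t\tau-cAd+kA\tau=r_\tau,\\
&\partial_tm+\mu\cu(\theta\cu m)=r_m,\qquad\partial_tH-\nu\Delta H=r_H,
\end{align*}
where
\begin{equation}\label{u2}
\|(r_d,r_\tau)\|_{s-2}+\|(r_m,r_H)\|_{s-1}\le C(\cN+\epsilon\cS).
\end{equation}

Next we check that
\begin{equation}\label{u3}
\|[D_t,A^{s/2}]p\|_0\le C\cN .
\end{equation}
The commutator is the sum of the terms $A^i[D_t,A]A^jp$ with $i+j=s/2-1$. The operator $[D_t,A]$ is of order two. By \eqref{u1}, its second order coefficients are bounded by $C$ in $H^{s-2}$. Its first order coefficients are bounded by $C$ in $H^{s-3}$ and by $C\cN$ in $H^{s-2}$. For $j=0$ we get
\[
\|[D_t,A]p\|_{s-2}\le C\|p\|_s+C\cN\|p\|_{s-1}\le C\cN .
\]
For $j\ge1$ we have $2i\le s-4$, hence $\|[D_t,A]A^jp\|_{2i}\le C\|p\|_s$. This proves \eqref{u3}.

Since $\|A^{(s-1)/2}f\|_0^2=\int\theta|\nabla A^{s/2-1}f|^2$ contains at most $s-2$ derivatives of $\theta$, we also have
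\[
\frac12\frac d{dt}\|A^{\frac{s-1}2}f\|_0^2=\la A^{\frac s2}f,A^{\frac s2-1}\partial_tf\ra+O(\|f\|_{s-1}^2),\qquad f=d,\tau .
\]

We now differentiate $\cE/2$. The singular terms $\mp\epsilon^{-1}\la A^{s/2}p,A^{s/2}d\ra$ cancel. The transport term in the equation for $p$ is handled by \eqref{u3} and an integration by parts. With $x=A^{s/2}d$ and $y=A^{s/2}\tau$, the second order terms in the equations for $d$ and $\tau$ produce the dissipation
\[
\int(\mu_*+c)x^2-2kxy+\beta ky^2 .
\]
This form is positive definite, because $(\mu_*+c)\beta>c\beta>k$. The equations for $m$ and $H$ give control of $\|\cu m\|_s^2+\|\nabla H\|_s^2$, up to $C\cN^2$. Moreover, \eqref{curl} and $\dv u=d+\tau+Q$ imply
\[
\cS\le C(\|(d,\tau,\cu m,\nabla H)\|_s+\cN).
\]
The time derivatives of $\bar p$ and $\bar\theta$ are bounded. Using \eqref{u1} and \eqref{u2}, we arrive at
\[
\frac{d\cE}{dt}+C^{-1}\cS^2\le C\cN^2+C\cS(\cN+\epsilon\cS).
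\]
For small $\epsilon$, Young's inequality gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unif}]
(a) As long as $\Theta\le2R$ and $\cE\le2\cE(t_0)$, we have $|U|_s\le C$. Then $\theta$ is Lipschitz in time with values in $H^{s-1}$, hence H\"older continuous with values in $H^s$. Together with Lemma \ref{energy}, this shows that both inequalities remain strict for a time $\delta$ independent of $\epsilon$.

(b) The bound on $|U|_s$ follows from Lemma \ref{energy} and Gronwall's inequality. Since $\bar Q=0$, the total energy
\[
\int\frac{e^{\epsilon p}}{\gamma-1}+\frac{\epsilon^2}2(\rho|u|^2+|H|^2)
\]
is conserved. It equals $(1+\epsilon\bar p)/(\gamma-1)+O(\epsilon^2)$, which gives the bound on $\bar p$.
\end{proof}

\section{Averaging of the acoustic energy and zero Mach number limit}

\subsection{Generalized solutions}

Fix $(U_0,Q)$. Let $F_p^0$, $F_v^0$ and $\cF=(F^0_\theta,F^0_m,F^0_H)$ be the limits at $\epsilon=0$ of the right-hand sides in \eqref{sf}, evaluated at $p=\bar p_0+q$ and $u=W+\theta\nabla\psi$. Thus
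\[
F^0_p=-u\cdot\nabla p-\gamma pS,\qquad F^0_\theta=-u\cdot\nabla\theta+\theta S-(\gamma-1)\theta d,
\]
and in $F_v,F_m$ one replaces $a$ by $1$ and $F_\theta$ by $F_\theta^0$. These are polynomials in $z$ of degree at most two. They are continuous in $t$, in $Z\in Y^{s-1}$ and in $z\in\mathcal H:=\dot H^{s-1}\times\dot H^{s-2}$, with $\cF$ taking values in $Y^{s-3}$. The set
\[
K_R=\{z:\|q\|_s+\|d\|_{s-1}\le R\}
\]
is compact in $\mathcal H$.

Let $\mathsf S_\theta(\alpha)$ be the group generated by $\partial_\alpha(q,d)=(-\gamma d,A_\theta q)$, with $\theta$ frozen. Put
\[
q_j=\la q,\phi_j\ra,\qquad\psi_j=\la\psi,\phi_j\ra,\qquad\zeta_j=\gamma^{-1/2}q_j+\mathrm i\lambda_j^{1/2}\psi_j .
\]
The group multiplies $\zeta_j$ by $e^{-\mathrm i\omega_j\alpha}$, and $e_j[U]=|\zeta_j|^2/2$.

If $n\ge0$ and $\lambda_n<\lambda_{n+1}$, let $\Pi_n$ be the spectral projection onto the modes $j>n$. The energy $E_n(\theta,z)=\sum_{j>n}|\zeta_j|^2/2$ is then a smooth function, and it is invariant under $\mathsf S_\theta$. Its derivative along the nonsingular part of \eqref{sf} is
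\begin{equation}\label{Rn}
\cR_n=D_\theta E_n[F^0_\theta]+\gamma^{-1}\la\Pi_nq,F^0_p\ra+\la\nabla\Pi_n\psi,F^0_v\ra .
\end{equation}
This is a polynomial in $z$ of degree at most three. It vanishes when $\Pi_nz=0$, because $E_n$ has a minimum there. We write $\sigma(f)$ for the integral of $f$ against a measure $\sigma$.

\begin{defn}
A \emph{generalized solution} on $[0,T]$, with data $(U_0,Q)$ and bound $R$, consists of $Z\in C([0,T];Y^{s-1})$ with $|Z|_s\le R$ and of a measurable family of probability measures $\sigma_t$ on $K_R$, such that:
\begin{itemize}
\item[(G1)] $\sigma_t$ is invariant under $\mathsf S_{\theta(t)}$ for almost every $t$;
\item[(G2)] $\partial_tZ=\sigma_t(\cF)$, and $Z(0)$ is the slow part of $U_0$;
\item[(G3)] for every $n\ge0$, on the set $I_n=\{t:\lambda_n<\lambda_{n+1}\}$, the function $\sigma_t(E_n)$ has a locally Lipschitz representative $\mathsf E_n$ with $\mathsf E_n'=\sigma_t(\cR_n)$; if $0\in I_n$, then $\mathsf E_n(0)=\sum_{j>n}e_j[U_0]$.
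\end{itemize}
\end{defn}

To a solution of \eqref{e1}--\eqref{e4} we associate $\sigma_t=\delta_{z(t)}$ and $\mathsf E_n(t)=E_n(\theta(t),z(t))$.

\begin{lem}\label{compact}
Let $(U_0^i,Q^i)\to(U_0,Q)$ in $X^s\times\cQ^s$. Suppose that $(Z^i,\sigma^i)$ have these data and the bound $R$ on $[0,T]$. Suppose that they are either generalized solutions, or solutions of \eqref{e1}--\eqref{e4} with $\epsilon_i\to0$ and $Q^i=Q$. Then there is a generalized solution $(Z,\sigma)$ with data $(U_0,Q)$ and bound $R$ such that, along a subsequence, $Z^i\to Z$ in $C([0,T];Y^{s-1})$, $dt\,\sigma^i_t\rightharpoonup dt\,\sigma_t$, and $\mathsf E^i_n\to\mathsf E_n$ locally uniformly on $I_n$ for each $n$.
\end{lem}

\begin{proof}
In the second case, \eqref{sf} and Proposition \ref{unif}(b) show that the differential equations in (G2) and (G3) hold up to errors $O(\epsilon_i)$, locally uniformly on the set where $\lambda_n<\lambda_{n+1}$.

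In both cases the $Z^i$ are therefore uniformly Lipschitz in $Y^{s-3}$, and a subsequence converges in $C([0,T];Y^{s-1})$. A compact subset of $I_n$ lies in $I_n^i$ for large $i$, and the $\mathsf E_n^i$ are uniformly Lipschitz on its subintervals. The measures $dt\,\sigma^i_t$ live on the compact set $[0,T]\times K_R$, so a subsequence converges weakly to a measure $dt\,\sigma_t$. The integrands $\cF$, $E_n$, $\cR_n$ converge uniformly on the relevant compact sets. Hence (G2) and (G3) pass to the limit.

For (G1), Duhamel's formula gives, in the norm of $L^2\times H^{-1}$ and for $z\in K_R$,
\[
\|\mathsf S_\theta(\alpha)z-\mathsf S_{\theta'}(\alpha)z\|\le C_\alpha\|\theta-\theta'\|_{L^\infty}.
\]
In the second case it also gives $\|z^i(t+\epsilon_i\alpha)-\mathsf S_{\theta^i(t)}(\alpha)z^i(t)\|\le C_\alpha\epsilon_i$. Let $\Phi$ be bounded and Lipschitz for this norm, and let $\chi\in C_c(0,T)$. In both cases we obtain
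\[
\int\chi(t)\,\sigma_t\big(\Phi\circ\mathsf S_{\theta(t)}(\alpha)-\Phi\big)\,dt=0 .
\]
Taking countably many $\Phi$ and $\alpha$ proves (G1).
\end{proof}

\subsection{The averaged equations}

Let $f$ be a continuous polynomial on $\mathcal H$ of degree at most three. It is the uniform limit on $K_R$ of its spectral truncations, which are finite sums of monomials in the $\zeta_j$ and their conjugates. A monomial with nonzero total frequency has mean zero for every invariant measure.

Let $[f]_j$ be the mean of the quadratic part of $f$ over the circle where $|\zeta_j|^2=2$ and all other modes vanish. Then
\begin{equation}\label{avg}
\sigma(f)=f(0)+\sum_{j\in J}[f]_j\,\sigma(|\zeta_j|^2/2)
\end{equation}
for a probability measure $\sigma$ on $K_R$ carried by the modes $j\in J$, in each of two cases:
\begin{itemize}
\item[(A)] $\sigma$ is invariant, the $\omega_j$ with $j\in J$ are distinct, and there is no resonance among them;
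\item[(B)] the $\zeta_j$ are independent and uniformly distributed on circles about the origin.
\end{itemize}

\begin{lem}\label{coeff}
One has $[\cF]_j=\big(0,\PP(|\nabla\phi_j|^2\nabla\theta)/(2\lambda_j),0\big)$. If $\lambda_j$ is simple and $\lambda_n<\lambda_{n+1}$, then $[\cR_n]_j=G_j$ for $j>n$, and $[\cR_n]_j=0$ for $j\le n$. Here $G_j$ is given by \eqref{rate} with $(w,\vartheta)=(W,\theta)$.
\end{lem}

\begin{proof}
We drop the index from $\phi_j,\lambda_j,b_j$. On the plane of the mode $j$ we have $q=q_j\phi$, $u=W+\psi_jb$ and $d=-\lambda\psi_j\phi$. The means of $q_j^2$, $\psi_j^2$, $q_j\psi_j$ over the circle are $\gamma$, $1/\lambda$, $0$. Moreover $F^0_\theta=h_0+\psi_jh_1$, where
\[
h_0=\theta^2\dv(W/\theta),\qquad
h_1=-b\cdot\nabla\theta+(\gamma-1)\lambda\theta\phi=\theta(\theta\Delta\phi+\gamma\lambda\phi).
\]
The components $F^0_\theta$ and $F^0_H$ are affine in $z$. The coefficient of $\psi_j^2$ in $F^0_m$ is
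\[
-\PP(\theta^{-1}b\cdot\nabla b+\theta^{-2}h_1b)
=-\PP\Big(\frac\theta2\nabla|\nabla\phi|^2+(\gamma-1)\lambda\phi\nabla\phi\Big)
=\frac12\PP(|\nabla\phi|^2\nabla\theta).
\]
This proves the first assertion.

If $j\le n$, then $\cR_n$ vanishes on the plane. If $j>n$, the nonnegative function $E_n-|\zeta_j|^2/2$ vanishes on the plane, and so does its differential. Thus $\cR_n$ coincides there with the derivative of $|\zeta_j|^2/2=q_j^2/(2\gamma)+\la d,\phi\ra^2/(2\lambda)$. Since $\la\dot\phi,\phi\ra=0$, this gives
\[
\cR_n=\gamma^{-1}q_j\la F^0_p,\phi\ra+\psi_j\la F^0_v,\nabla\phi\ra-\tfrac12\dot\lambda[F^0_\theta]\psi_j^2 .
\]
Consequently
\begin{align*}
[\cR_n]_j={}&-\la W\cdot\nabla\phi+\gamma S\phi,\phi\ra-\frac{\dot\lambda[h_0]}{2\lambda}\\
&+\frac1\lambda\la-W\cdot\nabla b-b\cdot\nabla W+\theta\dv\Psi(b)-k\nabla h_1,\nabla\phi\ra .
\end{align*}
Now $-\la W\cdot\nabla b,\nabla\phi\ra=\frac12\int|b|^2\dv(W/\theta)=\frac12\dot\lambda[h_0]$, so two terms cancel. Integration by parts in the others gives \eqref{rate}.
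\end{proof}

This lemma has two consequences.

First, every solution of \eqref{l1}--\eqref{l4}, \eqref{l5} defines a generalized solution. Indeed, take $\sigma_t$ as in (B), with $|\zeta_j|^2=2e_j(t)$. The series $\mathsf E_n=\sum_{j>n}e_j$ may be differentiated term by term, because $|G_j|\le C\lambda_j$.

Second, consider a generalized solution whose spectrum is simple at all times and has no resonance at almost all times. By (A), it is a solution of \eqref{l1}--\eqref{l4}, \eqref{l5}, with $e_j=\mathsf E_{j-1}-\mathsf E_j$.

\subsection{Weak-strong uniqueness}

The next lemma shows that the high modes receive no energy from the low ones. No assumption is made on crossings or resonances among the high modes.

\begin{lem}\label{tail}
Let $|Z|_s\le R$, and let $\sigma$ be an invariant probability measure on $K_R$. Suppose that $\lambda_1,\dots,\lambda_N$ are simple, and that $\omega_i+\omega_j\ne\omega_l$ whenever $i,j\le N<l$. Then
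\[
\sigma(\cR_N)\le C\sigma(E_N),
\]
where $C$ depends only on $R$, $N$, $\|Q\|_s$ and the gaps between $\lambda_1,\dots,\lambda_{N+1}$.
\end{lem}

\begin{proof}
Write $z=z'+z''$ with $z''=\Pi_Nz$, and correspondingly $\psi=\psi'+\psi''$. Put
\[
u''=\theta\nabla\psi'',\qquad u'=u-u'',\qquad h''=-u''\cdot\nabla\theta-(\gamma-1)\theta d''.
\]
Thus $h''$ is the contribution of $z''$ to $F_\theta^0$.

The polynomial $\cR_N$ vanishes for $z''=0$. Each monomial that is linear in $z''$ contains one mode above $N$ and at most two modes up to $N$. By hypothesis its frequency is not zero, so its mean vanishes. It remains to bound, pointwise on $K_R$, the terms of degree at least two in $z''$. Let
\[
E=E_N\simeq\|q''\|_0^2+\|\psi''\|_1^2,\qquad D=\|d''\|_0\simeq\|\psi''\|_2 .
\]
Then $\|h''\|_0\le CD$.

For the first term of \eqref{Rn} we use $E_N=E_0-\sum_{j\le N}|\zeta_j|^2/2$ and $D_\theta E_0[h]=-\frac12\int h|\nabla\psi|^2$. The terms in question are
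\[
-\frac12\int F^0_\theta|\nabla\psi''|^2-\int h''\nabla\psi'\cdot\nabla\psi''
-\sum_{j\le N}\big\la\gamma^{-1}q_jq''-\psi_jd'',\dot\phi_j[h'']\big\ra .
\]
By \eqref{pert}, $\|\dot\phi_j[h'']\|_1\le C\|h''\|_0$. So this expression is at most $CE+CE^{1/2}D$.

The second term of \eqref{Rn} contributes
\[
-\gamma^{-1}\la q'',u\cdot\nabla q''+u''\cdot\nabla q'+\gamma Sq''\ra\le CE .
\]
The third contributes
\[
-\la\nabla\psi'',u\cdot\nabla u''+u''\cdot\nabla u'\ra+\la u'',\dv\Psi(u'')\ra+k\la\Delta\psi'',h''\ra .
\]
The first product is at most $CE^{1/2}D$, and the second is at most $-\mu_*D^2$. The last one is at most $CE^{1/2}D$, because $h''=-(\gamma-1)\theta^2\Delta\psi''+O(|\nabla\psi''|)$. The sum of all contributions is thus at most $CE+CE^{1/2}D-\mu_*D^2\le CE$.
\end{proof}

An \emph{$N$-mode solution} is a solution of \eqref{l1}--\eqref{l4} for which $e_j=0$ for $j>N$, and $\lambda_1,\dots,\lambda_N$ are simple at all times. From now on $\rho$ denotes $1/\vartheta$, and we identify $Z$ with $(\rho,m,B)$. The equations for an $N$-mode solution are
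\begin{equation}\label{N1}
\partial_t\rho=-\dv(\rho w)
\end{equation}
and
\begin{equation}\label{N2}
\begin{aligned}
\partial_tm&=\PP\{\dv\Psi(w)-\dv(\rho w\otimes w)+\cu B\times B+\mathbf F(\rho,e)\},\\
\partial_tB&=\cu(w\times B)+\nu\Delta B,\qquad e_j'=G_j(\rho,w)e_j\quad(j\le N),
\end{aligned}
\end{equation}
with $w=W(t,Z)$. By \eqref{curl} and $\dv w=S$, they have the parabolic form
\begin{equation}\label{par}
\partial_t(\rho,m,B)=\big(k\vartheta\Delta\rho,\,-\mu\cu(\vartheta\cu m),\,\nu\Delta B\big)+f(t,Z,e).
\end{equation}
The first component of $f$ is $-w\cdot\nabla\rho-\rho Q-2k\vartheta^2|\nabla\rho|^2$. The others contain $\mathbf F$ and at most one derivative of $(w,B,\nabla\rho)$. If $\ell\ge3$ and $Q$ is bounded in $H^\ell$, Lemma \ref{spec}(a) gives
\begin{equation}\label{tame}
\|w\|_\ell+\|f\|_{Y^{\ell-1}}\le C(|Z|_{\ell-1},|e|,N)\,(1+|Z|_\ell).
\end{equation}
This constant does not depend on the spectral gaps.

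Where $\lambda_1,\dots,\lambda_N$ are simple, $f$ and $G_j$ are locally Lipschitz on $Y^3\times\R^N$, with values in $Y^2$ and $\R$. The energy estimate in $Y^3\times\R^N$ for the difference of two solutions therefore shows that an $N$-mode solution is determined by its initial value.

We call an $N$-mode solution \emph{regular} if the following holds. Whenever $\omega_i+\omega_j=\omega_l$ at some time, with $i,j\le N$, the eigenvalue $\lambda_l$ is simple and $\frac d{dt}(\omega_i+\omega_j-\omega_l)\ne0$ at that time.

\begin{prop}\label{ws}
Let $(Z,e)$ be a regular $N$-mode solution on $[0,T]$. Every generalized solution $(\tilde Z,\sigma)$ on $[0,T]$ with the same data satisfies
\begin{equation}\label{same}
\tilde Z=Z,\qquad\mathsf E_n=\sum_{j>n}e_j\quad\text{for all }n\le N .
\end{equation}
\end{prop}

\begin{proof}
By continuity there is a largest $t_0$ such that \eqref{same} holds on $[0,t_0]$. Suppose that $t_0<T$.

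Since $F^0_\theta$ is affine in $z$ and $\sigma_t(z)=0$, we have $\partial_t\tilde\theta=F^0_\theta(t,\tilde Z,0)$. Hence $\tilde\theta$ is $C^1$ in time, and it has the same value and the same derivative as $\vartheta$ at $t_0$. Only finitely many $l$ can resonate with $i,j\le N$. By regularity there is thus $\delta>0$ such that the first $N$ eigenvalues of $A_{\tilde\theta}$ are simple on $[t_0,t_0+\delta]$, and there is no resonance with $i,j\le N$ on $(t_0,t_0+\delta]$.

Lemma \ref{tail} gives $\mathsf E_N'\le C\mathsf E_N$ there, so that $\mathsf E_N=0$. Hence $\sigma_t$ is carried by the first $N$ modes. By \eqref{avg} and Lemma \ref{coeff}, $\tilde Z$ and the functions $\mathsf E_{j-1}-\mathsf E_j$ form an $N$-mode solution on $[t_0,t_0+\delta]$. It coincides with $(Z,e)$, which contradicts the choice of $t_0$.
\end{proof}

\subsection{Convergence}

\begin{prop}\label{limit}
Let $N\le\infty$. Let $(Z,e)$ be a solution on $[0,T_1)$ with data $(U_0,Q)$, such that $\lambda_j$ is always simple for $j\le N$ and $e_j=0$ for $j>N$. Suppose that every generalized solution with these data on an interval $[0,T']\subset[0,T_1)$ satisfies \eqref{same}. Then the conclusions of Theorem \ref{main}{\rm(ii)} hold for all $T<T_1$.

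If moreover $T_1<\infty$ and $\cK_{s-1}$ is bounded on $[0,T_1)$, then there is a generalized solution on an interval longer than $[0,T_1]$.
\end{prop}

\begin{proof}
Suppose first that a sequence $U^\epsilon$ has $|U^\epsilon|_s$ bounded on $[0,T']$, where $T'<T_1$. Lemma \ref{compact} and \eqref{same} give $Z^\epsilon\to Z$ in $C([0,T'];Y^{s-1})$, and $e_j[U^\epsilon]\to e_j$ uniformly for each $j$. Since $\sum\lambda_j^se_j[U^\epsilon]$ is bounded, \eqref{conv} holds on $[0,T']$. The weak limits follow from $\sigma_t(z)=0$ and Proposition \ref{unif}(b).

It remains to prove the bound on $[0,T]$. Choose $R_1>\sup_\epsilon|U_0^\epsilon|_s$ with the following property: for $t\le T$, every state $U$ for which $|\bar p-\bar p_0|\le1$ and the left side of \eqref{conv} is small enough satisfies $|U|_{s-1}\le R_1-1$. This number depends on the limit only through $\sup_{[0,T]}\cK_{s-1}$.

Let $T_\epsilon\le T$ be the largest time up to which $U^\epsilon$ exists with $|U^\epsilon|_{s-1}\le R_1$. By Proposition \ref{unif}, $U^\epsilon$ exists and has $|U^\epsilon|_s\le C$ on $[0,T_\epsilon+\delta]$, where $C$ and $\delta>0$ do not depend on $\epsilon$. Suppose that $T_\epsilon<T$ along a sequence, which we may take with $T_\epsilon$ convergent. The first paragraph applies on a fixed interval $[0,T']$ that contains $T_\epsilon$ for small $\epsilon$. It gives $|U^\epsilon(T_\epsilon)|_{s-1}\le R_1-1$, which is impossible. Hence $T_\epsilon=T$ for small $\epsilon$.

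Under the last hypothesis, $R_1$ and $\delta$ do not depend on $T<T_1$. It is then enough to apply Lemma \ref{compact} on $[0,T+\delta]$, with $T$ close to $T_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Proposition \ref{unif}(a) and Lemma \ref{compact} give a generalized solution near $t=0$. The spectral hypotheses persist on some interval $[0,T_1]$. As in the proof of Proposition \ref{ws}, Lemma \ref{tail} shows that we have an $N$-mode solution there, and it is regular. Propositions \ref{ws} and \ref{limit} give uniqueness and convergence for $T<T_1$.

By Proposition \ref{thin} below, the temperatures with simple spectrum and no resonance form a residual set. For such a temperature, any $z$ is the limit of its spectral truncations. This proves the density.
\end{proof}

\section{Generic absence of crossings and resonances}

\subsection{The size of the exceptional sets}

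Fix an integer $\ell\ge4$, and let $\mathcal P=\{\theta\in H^\ell:\theta>0\}$. A subset of $\mathcal P$ is called \emph{thin} if it is covered by countably many smooth submanifolds of codimension two. This notion is invariant under $\theta\mapsto1/\theta$.

Since $\mathcal P$ is separable, a set is thin as soon as the following holds: near each of its points, it lies in the zero set of a smooth map, with values in a Banach space, whose differential at that point has rank at least two.

For $\xi\in2\pi\mathbb Z^3\setminus\{0\}$, put $\hat\xi=\xi/|\xi|$ and $h_n=\cos(n\xi\cdot x)$. The directions $\hat\xi$ are dense in the sphere.

\begin{lem}\label{hf}
Let $(\phi_\alpha)$ be a smooth basis as in Lemma \ref{spec}{\rm(b)}. Then, up to a sequence that is precompact in $L^1$,
\begin{equation}\label{hf1}
D_\theta(\nabla\phi_\alpha\cdot\nabla\phi_\beta)[h_n]
=-2\theta^{-1}(\hat\xi\cdot\nabla\phi_\alpha)(\hat\xi\cdot\nabla\phi_\beta)\,h_n .
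\end{equation}
\end{lem}

\begin{proof}
We have $A_\theta\phi_\alpha=\sum_\beta M_{\alpha\beta}\phi_\beta$, where $M_{\alpha\beta}=\int\theta\nabla\phi_\alpha\cdot\nabla\phi_\beta$. Differentiate this identity in the direction $h_n$. Since $h_n$ is bounded in $C(\T^3)$, we find that
\[
\dv\big(\theta\nabla\dot\phi_\alpha[h_n]+h_n\nabla\phi_\alpha\big)\quad\text{is bounded in }L^2 .
\]
Let $y_n=-(n|\xi|\theta)^{-1}(\hat\xi\cdot\nabla\phi_\alpha)\sin(n\xi\cdot x)$. Then
\[
\theta\nabla y_n+h_n\nabla\phi_\alpha=h_nV+O(1/n)\quad\text{in }L^2,\qquad V=\nabla\phi_\alpha-\hat\xi(\hat\xi\cdot\nabla\phi_\alpha).
\]
As $V\perp\xi$, the sequence $\dv(h_nV)=h_n\dv V$ is bounded in $L^2$. Thus $A_\theta(\dot\phi_\alpha[h_n]-y_n)$ is precompact in $H^{-1}$. It follows that
\[
\nabla\dot\phi_\alpha[h_n]+\theta^{-1}\hat\xi(\hat\xi\cdot\nabla\phi_\alpha)h_n
\]
is precompact in $L^2$, which gives \eqref{hf1}.
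\end{proof}

If $g\not\equiv0$, the sequence $gh_n$ is bounded but not precompact in $L^1$. So a linear map that sends $h_n$ to $gh_n$, up to a precompact sequence, has infinite rank.

\begin{prop}\label{thin}
{\rm(a)} The set $\Sigma$ of all $\theta\in\mathcal P$ for which $A_\theta$ has a multiple eigenvalue is thin.

{\rm(b)} Let $i,j,l\ge1$. In the open set where $\lambda_i,\lambda_j,\lambda_l$ are simple, the zero set of $\Omega=\omega_i+\omega_j-\omega_l$ is the union of a thin set and of a hypersurface on which $D\Omega\ne0$.
\end{prop}

\begin{proof}
(a) It suffices to consider the set $\Sigma'$ where
\[
\lambda_{j-1}<\lambda_j=\dots=\lambda_{j+r-1}<\lambda_{j+r}\qquad(r\ge2),
\]
inside a neighborhood on which this group has a smooth basis. We number the basis $\phi_1,\dots,\phi_r$, and put
\[
g_1=|\nabla\phi_1|^2-|\nabla\phi_2|^2,\qquad g_2=2\nabla\phi_1\cdot\nabla\phi_2 .
\]
At a point of $\Sigma'$ the $\phi_\alpha$ are eigenfunctions. If $\nabla\phi_\alpha$ vanished on an open set, so would $\phi_\alpha$, contrary to unique continuation \cite[Section 17.2]{Ho}. Hence $\nabla\phi_1$ and $\nabla\phi_2$ are both nonzero at some point. By Lemma \ref{hf}, $Dg_2$ has infinite rank on $\Sigma'$.

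We split $\Sigma'$ into three parts, according to the dimension of the span of $g_1$ and $g_2$.

\emph{Dimension two.} The map $(M_{11}-M_{22},2M_{12})$ vanishes on $\Sigma'$. Its differential there is $h\mapsto(\int hg_1,\int hg_2)$, which has rank two.

\emph{Dimension one.} A constant rotation of $(\phi_1,\phi_2)$ rotates $(g_1,g_2)$ by twice the angle. So we may assume that $g_2=0$ and $g_1\ne0$ at the given point. Choose a bounded linear form $\Lambda$ on $L^1$ with $\Lambda(g_1)\ne0$ there. Near the point, this part of $\Sigma'$ lies in the zero set of $g_2-g_1\Lambda(g_2)/\Lambda(g_1)$. The differential of this map differs from $Dg_2$ by a map of rank at most one, so it has infinite rank.

\emph{Dimension zero.} This part lies in the zero set of $g_2$.

Thus each of the three parts is thin.

(b) Let
\[
\mathsf T=\frac{\nabla\phi_i\otimes\nabla\phi_i}{\omega_i}+\frac{\nabla\phi_j\otimes\nabla\phi_j}{\omega_j}-\frac{\nabla\phi_l\otimes\nabla\phi_l}{\omega_l},
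\qquad g=\operatorname{tr}\mathsf T .
\]
By \eqref{pert}, $D\Omega[h]=\frac\gamma2\int hg$. So we must show that $\{\Omega=0,\ g=0\}$ is thin. By Lemma \ref{hf},
\[
Dg[h_n]=-2\theta^{-1}(\hat\xi\cdot\mathsf T\hat\xi)h_n
\]
up to a precompact sequence. It is therefore enough to prove that $\mathsf T\not\equiv0$ whenever $\Omega=0$.

Suppose that $\Omega=0$ and $\mathsf T\equiv0$. The eigenvalue equations give
\[
\dv(\theta\mathsf T)=\frac\theta2\nabla g-\frac1{2\gamma}\nabla\big(\omega_i\phi_i^2+\omega_j\phi_j^2-\omega_l\phi_l^2\big).
\]
Hence the last bracket is constant. Its integral is $\Omega=0$, so it vanishes, and $|\phi_i|\le C|\phi_l|$.

Test the equation for $\phi_l$ with $\phi_i^2\phi_l/(\phi_l^2+\delta)$. The gradient of this function is bounded uniformly in $\delta>0$, and it vanishes where $\phi_l=0$. Letting $\delta\to0$ and writing $\eta=\phi_i/\phi_l$, we obtain
\[
\lambda_l=\int_{\{\phi_l\ne0\}}\theta\big(2\eta\nabla\phi_i\cdot\nabla\phi_l-\eta^2|\nabla\phi_l|^2\big)\le\int\theta|\nabla\phi_i|^2=\lambda_i .
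\]
This contradicts $\omega_l=\omega_i+\omega_j$.
\end{proof}

We shall use the Sard--Smale theorem \cite{Sm}: the regular values of a $C^r$ Fredholm map between separable Banach manifolds form a residual set, provided that $r>\max(0,\text{index})$. It has two consequences.
\begin{itemize}
\item[(S1)] Let $V\subset H^\ell$ be a finite-dimensional subspace. For a residual set of $\rho_*\in V^\perp$, a given thin set meets $\rho_*+V$ within countably many submanifolds of codimension two of $\rho_*+V$. To see this, project each covering submanifold onto $V^\perp$.
\item[(S2)] Let $\rho(t)$ be a $C^1$ path in $H^\ell$. For a residual set of $\chi\in H^\ell$, the path $\rho(t)+\chi$ misses a given thin set and is transversal to a given hypersurface. To see this, consider $(y,t)\mapsto y-\rho(t)$, with $y$ in the submanifold. Its index is $-1$ in the first case and $0$ in the second.
\end{itemize}

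The next lemma is a version of an observation of Aizenman \cite{Ai}.

\begin{lem}\label{avoid}
Let $O\subset\R^D$ be bounded and open, and let $\Gamma$ be a compact set whose $(D-1)$-dimensional Hausdorff measure is zero. Let $X$ be a smooth vector field on $[0,T]\times(O\setminus\Gamma)$ such that $X$ and $\dv X$ are bounded. Then, for almost every initial point, the trajectory does not reach $\Gamma$ up to time $T$, or up to its exit time from $O$ if this comes first.
\end{lem}

\begin{proof}
Consider initial points at distance at least $\delta$ from $\Gamma$. Cover $\Gamma$ by open balls $B_i$, centered on $\Gamma$, with radii $r_i<\delta/2$ and $\sum r_i^{D-1}<\eta$. A trajectory that reaches $\Gamma$ enters some $B_i$, and it first spends a time at least $r_i/C$ in $2B_i$. By Liouville's formula, the initial points whose trajectory is in $2B_i$ at a given time have measure at most $Cr_i^D$. Integrating in time, we see that those which enter $B_i$ have measure at most $Cr_i^{D-1}$. Now sum over $i$, let $\eta\to0$, and then let $\delta\to0$.
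\end{proof}

\subsection{Construction of regular solutions}

For $T,R>0$ and $n\ge1$, let $\cO(T,R,n)$ be the set of pairs $(U_0,Q)$ whose generalized solutions on $[0,T]$ with bound $R$, if there are any, satisfy the following conditions:
\begin{itemize}
\item[(O1)] for each of them, $\lambda_1,\dots,\lambda_n$ are simple on $[0,T]$;
\item[(O2)] for each of them, the set of times at which $\omega_i+\omega_j=\omega_l$ for some $1\le i,j,l\le n$ has measure less than $1/n$;
\item[(O3)] any two of them satisfy $\max_{[0,T]}\|Z-\tilde Z\|_{Y^0}<1/n$.
\end{itemize}

\begin{prop}\label{dense}
The set $\cO(T,R,n)$ is open and dense in $X^s\times\cQ^s$.
\end{prop}

\begin{proof}
The complement is closed by Lemma \ref{compact}. For (O2), note that a time which is resonant for infinitely many members of a convergent sequence is resonant for the limit.

To prove density, put $r=s+6$. By Proposition \ref{thin} and spectral truncation, it suffices to approximate pairs of the following kind: $Q$ is smooth, $Z_0\in Y^r$, the spectrum of $A_{\theta_0}$ is simple, and $e_j[U_0]=0$ for $j>N$. We may also assume that $|Z_0|_s\le R$, since otherwise the pair belongs to $\cO(T,R,n)$.

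Using Lemma \ref{spec}(b), fix $M\ge\max(n,N)$ so that $\omega_M>2\omega_N$ whenever $|Z|_s\le R+2$. Let $\Sigma_M\subset\Sigma$ be the closed set where one of $\lambda_1,\dots,\lambda_M$ is multiple. We regard it as a set of densities $\rho\in H^{r+2}$.

\emph{Step 1: a Galerkin solution without crossings.} Let $P_L$ be the projection onto the space $V_L$ of trigonometric polynomials of degree at most $L$. By (S1), choose $\rho_*\in V_L^\perp$ with $\|\rho_*\|_{r+2}\le1/L$ such that $\Sigma_M$ has codimension at least two in $\rho_*+V_L$.

Apply $P_L$ to the right-hand sides of the equations for $\rho,m,B$ in \eqref{N1}--\eqref{N2}, keeping $w=W(t,Z)$ and the equations for $e$. We obtain an ordinary differential equation for $\rho\in\rho_*+V_L$, divergence-free $m,B\in V_L^3$, and $e\in\R^N$. Its vector field is smooth for $\rho\notin\Sigma_M$.

On $\{|Z|_s<R+1\}$ the rates $G_1,\dots,G_N$ are bounded. So we can choose $C_*$ such that our trajectories leave
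\[
O=\{|Z|_s<R+1,\ |e|<C_*\}
\]
before time $T$ only through $|Z|_s=R+1$. The vector field is bounded on $O$.

Its divergence is bounded as well. Indeed, the eigenfunctions depend only on $\rho$, and they do not occur in the equation for $\rho$. They are therefore never differentiated when the divergence is computed.

By Lemma \ref{avoid}, we can choose an initial point whose trajectory $(Z_L,e_L)$ misses $\Sigma_M$ on $[0,T_L]$, where
\begin{equation}\label{exit}
T_L=T\qquad\text{or}\qquad|Z_L(T_L)|_s=R+1 .
\end{equation}
We take this point with all $e_j>0$, and within $1/L$, in $Y^r\times\R^N$, of
\[
(\rho_*+P_L\rho_0,\ P_Lm_0,\ P_LH_0,\ e[U_0]).
\]

The projection $P_L$ commutes with derivatives. So \eqref{par} and \eqref{tame} give, for $s<\ell\le r$,
\[
\frac d{dt}\|(\rho_L-\rho_*,m_L,B_L)\|_{Y^\ell}^2\le C(|Z_L|_{\ell-1})\big(1+\|(\rho_L-\rho_*,m_L,B_L)\|_{Y^\ell}^2\big).
\]
Here $k\vartheta_L\Delta\rho_*$ has been included in $f$. By induction on $\ell$, and then by the equations and \eqref{W}, we obtain
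\begin{equation}\label{gal}
|Z_L|_r+\|w_L\|_r+\|\partial_tZ_L\|_{Y^{r-2}}+\|\partial_tw_L\|_{r-2}\le C\quad\text{on }[0,T_L],
\end{equation}
where $w_L=W(t,Z_L)$. The constant depends neither on $L$ nor on the spectral gaps.

\emph{Step 2: the density path.} For a path $\varrho(t)$ of positive densities with constant mass, define
\[
w\{\varrho,m\}=\varrho^{-1}(m-\nabla\Delta^{-1}\partial_t\varrho).
\]
For every divergence-free $m$, this field satisfies $\partial_t\varrho+\dv(\varrho w)=0$ and $\PP(\varrho w)=m$. Since $\partial_t\rho_L=-P_L\dv(\rho_Lw_L)$, we have
\[
w\{\rho_L,m_L\}-w_L=-\rho_L^{-1}\nabla\Delta^{-1}(1-P_L)\dv(\rho_Lw_L).
\]

We now set $\varrho(t)=\rho_L(t)+\chi_L$, with a small time-independent $\chi_L\in H^{r+2}$. By (S2) and Proposition \ref{thin}(b), we can arrange that $\varrho$ misses $\Sigma_M$, and that the functions $\omega_i+\omega_j-\omega_l$ with $i,j,l\le M$ have only simple zeros on $[0,T_L]$.

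For fixed $L$, the path $\rho_L$ stays at a positive distance from $\Sigma_M$. So we may take $\chi_L$ so small that $\|\chi_L\|_{r+2}\le1/L$, and that each $\phi_j$ with $j\le N$ changes by at most $1/L$ in $H^r$. By \eqref{gal}, the field $\eta_L=w\{\varrho,m_L\}-w_L$ then satisfies
\begin{equation}\label{eta}
\|\eta_L\|_{r-1}+\|\partial_t\eta_L\|_{r-3}\le C/L .
\end{equation}

\emph{Step 3: an exact solution with this density.} We solve \eqref{N2}, without projection, with $\rho=\varrho$ prescribed and $w=w\{\varrho,m\}$. The initial value is $(m_L,B_L,e_L)(0)$. This is a semilinear parabolic system, coupled with ordinary differential equations. The eigenfunctions are now \emph{given} coefficients, and they are bounded in $H^r$ uniformly in $L$.

Let $(\hat m,\hat B,\hat e)=(m-m_L,B-B_L,e-e_L)$. Then
\begin{equation}\label{dw}
w-w_L=\varrho^{-1}\hat m+\eta_L .
\end{equation}
Put $y=\|(\hat m,\hat B)\|_{r-3}+|\hat e|$. By \eqref{gal}, the terms removed by $P_L$ in Step 1 are $O(1/L)$ in $H^{r-3}$. Using also \eqref{eta} and the choice of $\chi_L$, we get, as long as $y\le1$,
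\[
\|\partial_t\hat m+\mu\cu(\varrho^{-1}\cu\hat m)\|_{r-4}+\|\partial_t\hat B-\nu\Delta\hat B\|_{r-4}+|\hat e'|\le C(y+1/L).
\]
The parabolic energy estimate gives $y\le C/L$. So for large $L$ the solution exists on $[0,T_L]$. The equation then yields $\|\partial_t\hat m\|_{r-5}\le C/L$.

Define
\[
Q_L=\dv w-k\Delta(1/\varrho).
\]
This function has mean zero. By construction, $(\varrho,m,B,e)$ is an $N$-mode solution on $[0,T_L]$ with source $Q_L$. It is regular, by Step 2 and the choice of $M$.

Since $Q=\dv w_L-k\Delta(1/\rho_L)$ and $r-6=s$, it follows from \eqref{eta} and \eqref{dw} that
\[
\|Q_L-Q\|_{C^1([0,T_L];H^s)}\le C/L .
\]
Extend $Q_L-Q$ beyond $T_L$ as a $C^1$ function that is affine in $t$. Then $Q_L\to Q$ in $\cQ^s$.

Let $U_{0,L}$ be the datum with mean pressure $\bar p_0$, slow part $(\varrho,m,B)(0)$, mode energies $e_L(0)$, and the same phases as $U_0$ in the modes where these are defined. The spectrum of $A_{\theta_0}$ is simple, so $U_{0,L}\to U_0$ in $X^s$.

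\emph{Step 4: conclusion.} By Proposition \ref{ws}, every generalized solution with data $(U_{0,L},Q_L)$ agrees on $[0,T_L]$ with the solution just constructed. If $T_L=T$, then (O1)--(O3) hold. If $T_L<T$, then \eqref{exit} shows that $|Z(T_L)|_s>R$ for large $L$, so that there is no generalized solution on $[0,T]$ with bound $R$. In both cases $(U_{0,L},Q_L)\in\cO(T,R,n)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $\mathcal G_1$ be the intersection of the sets $\cO(T,R,n)$ over all rational $T>0$ and all integers $R,n\ge1$. The space $X^s\times\cQ^s$ is an open subset of a Fr\'echet space. By Proposition \ref{dense} and Baire's theorem, $\mathcal G_1$ is a dense $G_\delta$ set.

Let $(U_0,Q)\in\mathcal G_1$, and let $T^*$ be the supremum of the times $T$ for which a generalized solution exists on $[0,T]$. Proposition \ref{unif}(a) and Lemma \ref{compact} give $T^*>0$. Let $T<T^*$ be rational. By (O1) and (O2), every generalized solution on $[0,T]$ has simple spectrum at all times, and no resonance at almost all times. It therefore solves \eqref{l1}--\eqref{l4}, \eqref{l5}. By (O3) its slow part is unique, and \eqref{l4} then determines the $e_j$.

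Conversely, every solution of \eqref{l1}--\eqref{l4}, \eqref{l5} is a generalized solution. So we have a unique maximal solution, and it is defined on $[0,T^*)$. Proposition \ref{limit}, with $N=\infty$, gives (ii) and the blow-up criterion in (i).

It remains to arrange (iii). Let $g=|\nabla\phi_1|^2$. We first claim that $\lambda_1$ is simple and $\cu(g\nabla\theta)\ne0$ for a dense open set of $\theta$. Otherwise $\cu(g\nabla\theta)$ vanishes on some open set of temperatures where $\lambda_1$ is simple. Differentiating in the direction $h_n$, we get
\[
\cu\big(Dg[h_n]\nabla\theta-h_n\nabla g\big)=0 .
\]
Test this identity with $n^{-1}\sin(n\xi\cdot x)$ times a smooth field, and let $n\to\infty$. By Lemma \ref{hf},
\[
\hat\xi\times\big(2\theta^{-1}(\hat\xi\cdot\nabla\phi_1)^2\nabla\theta+\nabla g\big)=0 .
\]
By continuity this holds at every point and for every unit vector $\hat\xi$. Taking two independent directions orthogonal to $\nabla\phi_1(x)$, we find $\nabla g(x)=0$. So $|\nabla\phi_1|$ is constant. It vanishes at a maximum of $\phi_1$, hence everywhere, which is absurd. The claim follows.

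The pairs for which $A_{\theta_0}$ has simple spectrum form a dense $G_\delta$ set $\mathcal G_2$. On $\mathcal G_2$ the map $(U_0,Q)\mapsto\mathbf F(0)\in L^1$ is continuous. Hence the subset $\mathcal G_3$ where $\cu\mathbf F(0)\ne0$ is open in $\mathcal G_2$. It is also dense, by the claim and because $\mathbf F(0)$ is affine in $e_1[U_0]$. Since $\mathbf F$ is continuous in time, the set $\mathcal G=\mathcal G_1\cap\mathcal G_3$ has all the required properties. \qed

\end{document}
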